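\documentclass[12pt]{article}

\usepackage[width=17.5cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Cyc}{\mathbf{Cyc}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\HZ}{\mathsf{H}\Z}
\newcommand{\KMil}{\mathbf{K}^{\mathrm{M}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sm}{\operatorname{Sm}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
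\let\minus=\smallsetminus

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The perverse homotopy heart of integral motives\\ over excellent schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The heart of the perverse homotopy $t$-structure on integral motives over
  an excellent scheme with a dimension function is identified with Rost's
  category of cycle modules. This confirms a conjecture of Ayoub in arbitrary,
  possibly mixed, characteristic, without inverting any prime. The proof also
  removes resolution of singularities from the description of this
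  $t$-structure in terms of fields, for all motivic spectra.
\end{abstract}

\section{Introduction}

Over a perfect field, Morel's stable connectivity theorem \cite{morel}
provides the homotopy $t$-structure, and D\'eglise \cite{deglise.modules}
identified its heart in the category of motives with the category of cycle
modules introduced by Rost \cite{rost}. An object of the heart is therefore
encoded by its values on fields, together with restrictions, norms, residues,
and an action of Milnor $K$-theory. Its cohomology is computed by an explicit
complex of Gersten type. Feld \cite{feld} obtained a Milnor-Witt version for
the whole motivic stable homotopy category.

Over more general bases Morel's connectivity statement fails
\cite{ayoub.counter}. Ayoub constructed a substitute, the perverse homotopy
$t$-structure \cite{ayoub.six}, and conjectured that its heart is again the
category of cycle modules, now taken over the base; see the introductions of
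\cite{bd} and \cite{dfj}. Bondarko and D\'eglise \cite{bd} defined this
$t$-structure over any scheme with a dimension function. They characterized it
by values on fields, assuming a form of resolution of singularities.
Alterations supply this assumption with rational coefficients (see also
\cite{dfjk}), or for schemes over a field once the exponential characteristic
is inverted. In these two situations D\'eglise, Feld, and Jin \cite{dfj} proved
the conjecture, together with its Milnor-Witt refinement. To the author's
knowledge, the integral statement has remained open even over $\Spec(\Z)$ and
over the affine line over a finite field.

Theorem~\ref{thm:main} proves it in general. If $S$ is an excellent Noetherian
scheme of finite dimension with a dimension function, then evaluation on
fields is an equivalence
\[ h_0\colon \DM(S)^\heartsuit \xrightarrow{\ \simeq\ } \Cyc(S) \]
from the heart of the category of modules over integral motivic cohomology to
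the category of cycle modules over $S$. For $S=\Spec(\Z)$, an object of the
heart thus amounts to a cycle module over $\Q$, one over each $\FF_p$, and
residue maps between them which obey Rost's rules. Its only homotopy groups
over $\Z$ are the kernel and the cokernel of
\[ M(\Q)\xrightarrow{\ (\partial_p)\ }\bigoplus_p M(\FF_p). \]

The starting point is the method by which R\"ondigs \cite{roendigs} approaches
the motivic sphere spectrum over $\Z$. Connectivity of a motivic spectrum is
tested on the residue fields of the base, and Druzhinin's theorem converts it
into the vanishing of homotopy groups, at a cost equal to the dimension of the
base. In \cite{roendigs} this cost is one degree, which has to be recovered by
other means. Here the method is applied to all local schemes at once. The cost
is then exactly the shift built into the perverse $t$-structure, so that
nothing has to be recovered. This replaces resolution of singularities
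(Theorem~\ref{thm:criterion}). Only the method of \cite{roendigs} is used, not
its computations.

The remaining difficulty is to produce a motivic spectrum from a cycle module.
Rost's complexes are functorial for closed embeddings only up to homotopy, and
their cohomology sheaves are spread over several degrees. The spectrum will be
glued along the dimension filtration of $S$. At each step the attaching map
turns out to be determined by a single homomorphism of presheaves of abelian
groups (Lemma~\ref{lem:maps}), so no higher coherences arise. The local
vanishing behind this is Quillen's argument \cite{quillen}, in the relative
form familiar from \cite{gillet-levine,schmidt-strunk}. The case of a field
follows D\'eglise's construction, supplemented by Lemma~\ref{lem:rigid} to
cover imperfect fields.

Theorem~\ref{thm:criterion} holds for all motivic spectra, and it may be useful
on its own. The heart, however, is determined here only for motives, or
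equivalently for the objects on which the Hopf map acts trivially
(Proposition~\ref{prop:heart}). The integral form of the Milnor-Witt refinement
is not proved in this paper.

\subsubsection*{Notation}

Throughout, $S$ is an excellent Noetherian scheme of finite Krull dimension,
and $\delta\colon S\to\Z$ is a dimension function: it drops by one along every
immediate specialization. Put $S_{\geq n}=\{t\in S:\delta(t)\geq n\}$. An
$S$-scheme is separated and of finite type. For a point $x$ of an $S$-scheme
$X$ lying over $t$, set $\delta(x)=\delta(t)+\operatorname{trdeg}(k(x)/k(t))$.
This is a dimension function on $X$, with maximum $\delta(X)$. Smooth
$S$-schemes are tacitly of pure relative dimension. The local scheme of $X$ at
$x$ is $X_{(x)}$, its henselization is $X_{(x)}^h$, and the fiber over $t\in S$
is $X_t$.

The motivic stable homotopy category is $\SH(S)$, with unit $\unit$ and Hopf
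map $\eta$. The category $\DM(S)$ of motives consists of the modules over
Spitzweck's motivic cohomology spectrum $\HZ$, which is stable under base
change \cite{spitzweck}. The six operations are used freely. Write
$\Sigma^{s+(w)}=\Sigma^{s+w,w}$. For $\E\in\SH(S)$, a smooth $S$-scheme $Y$,
and an arbitrary $S$-scheme $f\colon X\to S$, set
\[ \pi_s\E(Y)=\bigoplus_{w\in\Z}[\Sigma^{s+(w)}Y_+,\E],\qquad
   H_p(X,\E)=\bigoplus_{w\in\Z}[\Sigma^{p+(w)}f_!\unit_X,\E]. \]
All maps between such groups are homogeneous for the weight $w$, which is
mostly suppressed. Values on localizations and henselizations are the usual
filtered colimits.

\section{Cycle modules}
\label{sec:cycle}

An \emph{$S$-field} is a field $F$ with a morphism $\Spec(F)\to S$ such that
$F$ is finitely generated over the residue field of the image point $t$. It is
said to lie over $t$, and $\delta(F)$ is defined as for points. A
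\emph{valuation} $v$ on $F$ always means a discrete valuation whose ring
$\OO_v$ is a local ring of an $S$-scheme with function field $F$.

\begin{defn}[\cite{rost}]\label{def:cycle}
  A \emph{cycle module} $M$ over $S$ assigns to every $S$-field $F$ a graded
  module $M(F)$ over Milnor $K$-theory $\KMil(F)$. It comes with maps
  $\res\colon M(F)\to M(L)$ for extensions $L/F$ and
  $\cores\colon M(L)\to M(F)$ for finite extensions, both of degree $0$, and
  $\partial_v\colon M(F)\to M(k(v))$ of degree $-1$ for valuations. The
  following rules are imposed.
  \begin{description}
  \item[R1] The maps $\res$ and $\cores$ are functorial. For $L/F$ finite and
    $F'/F$ arbitrary,
    $\res_{F'/F}\cores_{L/F}=\sum_{\mathfrak p} l_{\mathfrak p}
    \cores_{k(\mathfrak p)/F'}\res_{k(\mathfrak p)/L}$, where $\mathfrak p$
    runs through the primes of $L\otimes_FF'$ and $l_{\mathfrak p}$ is the
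    length at $\mathfrak p$.
  \item[R2] The map $\res$ is $\KMil(F)$-linear, and both projection formulas
    hold for $\cores$.
  \item[R3a] If $v$ extends $v'$ with ramification index $e$, then
    $\partial_v\res=e\cdot\res\partial_{v'}$.
  \item[R3b] For finite extensions,
    $\partial_v\cores=\sum_{v'|v}\cores\partial_{v'}$.
  \item[R3c] If $v$ is a valuation on $L$ which is trivial on $F$, then
    $\partial_v\res_{L/F}=0$.
  \item[R3d] In the situation of R3c,
    $\partial_v(\{\pi\}\res_{L/F}a)=\res_{k(v)/F}a$ for a uniformizer $\pi$.
  \item[R3e] If $u\in\OO_v^\times$, then
    $\partial_v(\{u\}a)=-\{\bar u\}\partial_va$.
  \end{description}
  For points $x$ and $y\in\overline{\{x\}}$ of an $S$-scheme $X$ with
  $\delta(y)=\delta(x)-1$, let $\partial^x_y=\sum_v\cores\partial_v$, summed
  over the points above $y$ in the normalization of $\overline{\{x\}}$. The
  last two axioms require that the $\partial^x_y$ define a homomorphism $d$
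  (FD) with $d\circ d=0$ (C) on the groups
  \[ C_p(X,M)=\bigoplus_{x\in X,\ \delta(x)=p}M(k(x)). \]
  The homology of this complex is $A_p(X,M)$. Its part of weight $w$ comes from
  the elements of degree $p-w$. Cycle modules form an abelian category
  $\Cyc(S)$.
\end{defn}

\begin{example}\label{ex:milnor}
  Milnor $K$-theory is a cycle module \cite{kato}. The weight $p$ part of
  $A_p(X,\KMil)$ is the Chow group $\mathrm{CH}_p(X)$ of cycles of
  $\delta$-dimension $p$.
\end{example}

\begin{example}\label{ex:truncation}
  Let $M_{\leq n}$ agree with $M$ on the fields over points $t$ with
  $\delta(t)\leq n$, and vanish on all other fields. The residue field of a
  valuation lies over a specialization of the point below its fraction field.
  Hence $M_{\leq n}$ is a submodule of $M$. The quotient is denoted $M_{>n}$.
\end{example}

Three kinds of \emph{basic maps} on the groups $A_\ast(X,M)$ will be needed.
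A smooth morphism $g\colon Y\to X$ of relative dimension $r$ gives
$g^\ast\colon C_p(X,M)\to C_{p+r}(Y,M)$, by restriction to the generic points
of the fibers. This is a chain map. Indeed, normalization commutes with smooth
base change, and a point of codimension one in $g^{-1}(\overline{\{x\}})$
either lies over $x$ or is generic in the fiber over a point of codimension
one. The first case contributes zero by R3c. The second is covered by R3a and
R1, with all multiplicities equal to one. Next, multiplication by $\{u\}$ for
$u\in\OO(X)^\times$ anticommutes with $d$ by R3e and R2. Finally, a closed
subset $Z\subset X$ gives a short exact sequence of complexes, and thus a
boundary map $\partial\colon A_p(X\minus Z,M)\to A_{p-1}(Z,M)$.

The functor $M\mapsto C_\ast(X,M)$ is exact, so homological algebra gives the
following statement.

\begin{lemma}\label{lem:connecting}
  The connecting homomorphism associated with a short exact sequence of cycle
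  modules commutes with smooth pullback. It anticommutes with multiplication by
  units and with boundary maps.
\end{lemma}

Suppose for the rest of this section that $S=\Spec(k)$ for an arbitrary field
$k$, with $\delta=0$. If $X$ is smooth of dimension $r$, write
$A^0(X,M)=A_r(X,M)$.

\begin{theorem}[Rost {\cite[2.2, 6.1, 8.6, \S12]{rost}}]\label{thm:rost}
  Let $M$ be a cycle module over $k$.
  \begin{enumerate}
  \item For every $F$, the map $d\colon M(F(x))\to\bigoplus_yM(k(y))$, with $y$
    running through the closed points of $\A^1_F$, is surjective, and
    $\partial_\infty+\sum_y\cores\partial_y=0$.
  \item If $X$ is smooth of dimension $r$, then $A_p(X_{(x)},M)=0$ for $p<r$.
  \item Pullback along $X\times\A^1\to X$ is an isomorphism on $A_\ast(-,M)$.
  \item Smooth pullback extends, by deformation to the normal cone, to a
    presheaf structure on $A^0(-,M)$ over $\Sm_k$, compatible with
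    multiplication by units.
  \end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:rigid}
  Let $M,M'$ be cycle modules over $k$. Every family of homomorphisms
  $\theta\colon A^0(X,M)\to A^0(X,M')$ of degree zero, for $X\in\Sm_k$, which
  commutes with smooth pullback and with multiplication by units is induced by
  a unique morphism $M\to M'$.
\end{lemma}

\begin{proof}
  Let $x$ be a point of a smooth scheme $X$ of dimension $r$. By
  Theorem~\ref{thm:rost}(2), the sequence
  \[ 0\to A^0(X_{(x)},M)\to C_r(X_{(x)},M)\to\dotsb\to
     C_{\delta(x)}(X_{(x)},M)=M(k(x))\to0 \]
  is exact. Induction on the codimension of $x$ yields unique maps
  $\theta_{X,x}\colon M(k(x))\to M'(k(x))$ which extend $\theta$ to a chain
  map. The same induction shows that they commute with smooth pullback and with
  multiplication by units of $X_{(x)}$. In particular they are
  $\KMil(k(x))$-linear. Every finitely generated extension of $k$ is a residue
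  field of an affine space, so uniqueness follows.

  Let $Y\to X$ be smooth, and let $y$ be any point over $x$. Then
  \begin{equation}\label{eq:theta-res}
    \theta_{Y,y}\circ\res_{k(y)/k(x)}=\res_{k(y)/k(x)}\circ\,\theta_{X,x}.
  \end{equation}
  This is already known if $y$ is generic in the fiber. Otherwise use that the
  fiber is regular to choose a generization $y'$ of $y$ in it such that the
  local ring of $\overline{\{y'\}}$ at $y$ is a discrete valuation ring. By R3d,
  $\res_{k(y)/k(x)}=\partial^{y'}_y\circ\{\pi\}\circ\res_{k(y')/k(x)}$. So
  \eqref{eq:theta-res} follows by induction on the codimension of $y$ in the
  fiber.

  Now let $F\subset L$ be presented as residue fields of points $x\in X$ and
  $x'\in X'$. They define a point of $X\times X'$ with residue field $L$. Apply
  \eqref{eq:theta-res} to both projections. The result is
  $\theta_{X',x'}\res_{L/F}=\res_{L/F}\theta_{X,x}$. Taking $F=L$ shows that
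  $\theta_{X,x}$ depends only on the field, and in general it commutes with
  $\res$. Every $\partial_v$ is a component of the differential on some affine
  space, so it commutes with $\theta$ as well. Theorem~\ref{thm:rost}(1)
  expresses $\cores$ for a simple extension in terms of residues. Every finite
  extension is a tower of simple ones, which completes the proof.
\end{proof}

\section{Connectivity and dimension}
\label{sec:connectivity}

A motivic spectrum over a scheme $V$ is \emph{connective} if it belongs to the
subcategory generated under colimits and extensions by the objects
$\Sigma^{0+(w)}X_+$, for $X\in\Sm_V$ and $w\in\Z$. It is $n$-connective if it
is an $n$-fold suspension of a connective one. The two results below are the
ones combined in \cite[Theorems 5.1 and 5.2]{roendigs}.

\begin{theorem}\label{thm:input}
  Let $V$ be a Noetherian scheme of finite Krull dimension, and let
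  $\E\in\SH(V)$.
  \begin{enumerate}
  \item \textup{(Bachmann-Hoyois \cite[Prop.~B.3]{bachmann-hoyois})} The
    spectrum $\E$ is connective if and only if its pullback to every residue
    field of $V$ is connective.
  \item \textup{(Druzhinin \cite[Theorem V]{druzhinin})} If $\E$ is connective,
    then $\pi_s\E(V)=0$ for $s<-\dim V$.
  \end{enumerate}
\end{theorem}

\begin{defn}[\cite{bd}]\label{def:t}
  The \emph{perverse homotopy $t$-structure} on $\SH(S)$ has its nonnegative
  part generated under colimits and extensions by the objects
  $\Sigma^{\delta(X)+(w)}f_!\unit_X$, for all $S$-schemes $f\colon X\to S$ and
  all $w\in\Z$. On $\DM(S)$ the generators are smashed with $\HZ$. The hearts
  are denoted $\SH(S)^\heartsuit$ and $\DM(S)^\heartsuit$. The \emph{fiber
  homology} of $\E$ at an $S$-field $F$ is
  \[ h_s\E(F)=H_{s+\delta(F)}(\Spec(F),\E), \]
  where the summand of weight $w$ is placed in degree $\delta(F)-w$.
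\end{defn}

The functors $h_s$ are homological. They commute with filtered colimits,
because $f_!\unit_X$ is compact. A closed subset $Z\subset X$ gives the
localization sequence
\[ \dotsb\to H_p(Z,\E)\to H_p(X,\E)\to H_p(X\minus Z,\E)
   \xrightarrow{\partial}H_{p-1}(Z,\E)\to\dotsb. \]
The finite filtration by the dimension of $Z$ produces the niveau spectral
sequence
\begin{equation}\label{eq:niveau}
  E^1_{p,s}=\bigoplus_{x\in X,\ \delta(x)=p}h_s\E(k(x))\ \Longrightarrow\
  H_{p+s}(X,\E).
\end{equation}
If $X$ is smooth of relative dimension $r$ with trivial tangent bundle, then
$\Sigma^{r+(r)}f_!\unit_X\simeq X_+$, so $H_{s+r}(X,\E)\cong\pi_s\E(X)$. Such
schemes generate $\SH(S)$. Hence $\E$ vanishes as soon as $h_\ast\E$ does.

\begin{lemma}\label{lem:milnor}
  Let $\E\in\SH(S)$ and $t\in S$. Then $h_s\E$ vanishes on all fields over $t$
  if it vanishes on the purely transcendental extensions of $k(t)$. The same
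  holds for a map $h_s\E\to h_s\E'$ induced by a map of motivic spectra.
\end{lemma}

\begin{proof}
  For an $S$-field $F$, homotopy invariance identifies $H_{p+1}(\A^1_F,\E)$
  with $H_p(\Spec(F),\E)$. The restriction from this group to $F(x)$ is split
  injective: a retraction is multiplication by the unit $x$, followed by the
  boundary map at the origin. The localization sequence then shows that
  $h_s\E(F(x))\to\bigoplus_yh_s\E(k(y))$ is surjective, where $y$ runs through
  the closed points of $\A^1_F$. Any field over $t$ arises from a purely
  transcendental extension of $k(t)$ by some number $m$ of simple algebraic
  extensions. If $F$ needs at most $m-1$ of them, then so does $F(x)$. Induction
  on $m$ gives both statements.
\end{proof}

Under a resolution hypothesis, the next statement is due to Bondarko and
D\'eglise \cite{bd}.

\begin{theorem}\label{thm:criterion}
  An object $\E\in\SH(S)$ is nonnegative for the perverse homotopy
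  $t$-structure if and only if $h_s\E=0$ for $s<0$. It is nonpositive if and
  only if $h_s\E=0$ for $s>0$.
\end{theorem}

\begin{proof}
  By definition, $\E$ is nonpositive if and only if $H_p(X,\E)=0$ whenever
  $p>\delta(X)$. Passing to colimits in one direction, and using
  \eqref{eq:niveau} in the other, proves the second statement.

  The main point is that a generator $\Sigma^{\delta(X)}f_!\unit_X$ has no fiber
  homology in negative degrees. Consider first a field $k$ with $\delta=0$. Let
  $\sN\in\SH(k)$ be right orthogonal to all connective spectra. For $s\geq0$,
  $h_s\sN$ vanishes on purely transcendental extensions of $k$, and hence
  everywhere by Lemma~\ref{lem:milnor}. By \eqref{eq:niveau}, $H_p(X,\sN)=0$ for
  $p\geq\dim X$. Since this holds for all such $\sN$, the spectrum
  $\Sigma^{\dim X}f_!\unit_X$ is connective over $k$.

  Return to a general $S$. By localization and generic flatness, one may assume
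  that $X$ is integral and that all fibers of $g\colon X\to Z$ have dimension at
  most $e=\delta(X)-\delta(Z)$, where $\iota\colon Z\to S$ is the reduced
  closure of $f(X)$. The functor $g_!$ commutes with base change. Thus the
  previous paragraph and Theorem~\ref{thm:input}(1) show that
  $\G=\Sigma^eg_!\unit_X$ is connective over $Z$. The generator in question is
  $\Sigma^{\delta(Z)}\iota_\ast\G$. Its fiber homology vanishes on fields not
  lying over $Z$, and agrees with that of $\Sigma^{\delta(Z)}\G$ on the others.

  By Lemma~\ref{lem:milnor} it suffices to evaluate at $F=k(\xi)$, where $\xi$
  is the generic point of $\A^r_t$ for some $t\in Z$ and $r\geq0$. Let $V$ be
  the local scheme of $\A^r_Z$ at $\xi$. Its dimension is
  $c=\delta(Z)-\delta(t)$, and $V\minus\{\xi\}$ has dimension at most $c-1$.
  Localization gives an exact sequence
  \[ \pi_{p-r+1}\G(V\minus\{\xi\})\to H_p(\Spec(F),\G)\to\pi_{p-r}\G(V). \]
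  Pullback preserves connectivity, so Theorem~\ref{thm:input}(2) applies over
  $V$ and over $V\minus\{\xi\}$. Both outer terms vanish for $p<r-c$. Since
  $r-c+\delta(Z)=\delta(F)$, this says that
  $h_s(\Sigma^{\delta(Z)}\G)(F)=0$ for $s<0$.

  It follows that every nonnegative object has no fiber homology in negative
  degrees. Conversely, suppose $h_s\E=0$ for $s<0$. The long exact sequence of
  the truncation triangle shows $h_s(\tau_{<0}\E)=0$ for $s<0$, and the second
  statement gives the same for $s\geq0$. Hence $\tau_{<0}\E=0$.
\end{proof}

\begin{corollary}\label{cor:faithful}
  The perverse homotopy $t$-structure on $\SH(S)$ is nondegenerate. On its
  heart the functor $h_0$ is exact and conservative, and hence faithful.
\end{corollary}

\begin{proposition}\label{prop:heart}
  The forgetful functor $\DM(S)\to\SH(S)$ is $t$-exact. It identifies
  $\DM(S)^\heartsuit$ with the full subcategory of those
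  $\E\in\SH(S)^\heartsuit$ for which $\eta$ acts trivially on $h_0\E$.
\end{proposition}

\begin{proof}
  The cofiber of the map $\unit/\eta\to\HZ$ extending the unit is
  $2$-connective. By Theorem~\ref{thm:input}(1) this may be checked over prime
  fields. There $\HZ$ is the zero slice of $\unit/\eta$ by \cite{levine}, and
  the fiber $\mathsf{f}_1(\unit/\eta)$ is $1$-connective by the proof of
  \cite[Lemma 3.24]{rso}. (The statement also follows from the Hopkins-Morel
  equivalence, now known over every base \cite{bachmann-hopkins}.) In
  particular $\HZ$ is connective.

  Smashing with a connective spectrum preserves nonnegative objects. Indeed, if
  $Y$ is smooth of relative dimension $r$ with trivial tangent bundle, then
  $Y_+\wedge f_!\unit_X\simeq\Sigma^{r+(r)}g_!\unit$ for
  $g\colon X\times_SY\to S$, and $\delta(X\times_SY)\leq\delta(X)+r$. So the
  forgetful functor is right $t$-exact. It is left $t$-exact by adjunction.

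  On hearts it is therefore exact and conservative, with left adjoint
  $\tau_{\leq0}(\HZ\wedge-)$, and so it is monadic. By the first paragraph, the
  unit of this monad at $\E$ is the projection onto the cokernel of
  $\eta\colon\Sigma^{0+(1)}\E\to\E$. The algebras over a monad whose unit is an
  epimorphism form the full subcategory of objects on which the unit is
  invertible. These are the objects with $\eta=0$, and
  Corollary~\ref{cor:faithful} allows one to test this on $h_0$.
\end{proof}

\section{Borel-Moore homology}
\label{sec:bm}

Let $\E\in\DM(S)$. The groups $H_\ast(X,\E)$ are covariant for proper maps, and
motivic cohomology of $X$ acts on them. A smoothable local complete
intersection morphism $g\colon Y\to X$ of virtual relative dimension $r$
induces a Gysin map $g^!\colon H_p(X,\E)\to H_{p+r}(Y,\E)$, given by
multiplication with the fundamental class of $g$. The following properties are
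part of the formalism of \cite{deglise.bivariant,djk}. Signs follow the Koszul
rule for the topological degree $p+w$.
\begin{description}
\item[G1] Gysin maps are functorial, are linear over motivic cohomology, and
  satisfy the projection formulas. For an open embedding, $g^!$ is the
  restriction. For a vector bundle it is an isomorphism.
\item[G2] If $g$ is flat, $g^!$ commutes with proper pushforward and with
  boundary maps under base change.
\item[G3] Boundary maps commute with proper pushforward and anticommute with
  multiplication by units. If $i\colon Z\to X$ is an effective Cartier divisor
  with equation $f$, then $i^!a=\partial(\{f\}\cdot a|_{X\minus Z})$. This fixes
  the sign of $\partial$.
\item[G4] For $X$ smooth of relative dimension $r$, the fundamental class gives
  an isomorphism $\pi_s\E(X)\cong H_{s+r}(X,\E)$. It turns restriction along a
  morphism $g$ of smooth $S$-schemes into $g^!$.
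\end{description}

The next statement goes back to D\'eglise \cite{deglise.modules} over perfect
fields; see \cite{dfj} for general bases. A proof is included to make clear
that no prime has to be inverted.

\begin{proposition}\label{prop:cycle}
  For $\E\in\DM(S)$, each $h_s\E$ is a cycle module, and the rows of the first
  page of \eqref{eq:niveau} are the complexes $C_\ast(X,h_s\E)$. For
  $\E\in\DM(S)^\heartsuit$ there result natural isomorphisms
  \[ H_p(X,\E)\cong A_p(X,h_0\E). \]
  They are compatible with pushforward along closed embeddings and with the
  basic maps. Up to a universal sign, they are also compatible with the
  connecting homomorphisms of short exact sequences in the heart.
\end{proposition}

\begin{proof}
  Extensions of $S$-fields, and inclusions of an $S$-field or a valuation ring
  into a valuation ring, define flat local complete intersection morphisms.
  These spread out to morphisms of affine $S$-schemes with the same properties.
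  Define $\res$ as the Gysin map, $\cores$ as the pushforward, and $\partial_v$
  as the boundary map for $\Spec(\OO_v)$. Milnor $K$-theory acts through its
  identification with the diagonal part of motivic cohomology, under which
  norms are pushforwards \cite{totaro}.

  One computation of multiplicities is required. Let $g\colon Z\to\Spec(F)$ be
  a local complete intersection morphism, essentially of finite type, where $Z$
  is Artinian local of length $l$. Then
  \begin{equation}\label{eq:length}
    g^!=l\cdot g_{\mathrm{red}}^!
  \end{equation}
  under $H_\ast(Z,\E)=H_\ast(Z_{\mathrm{red}},\E)$. To see this, write $Z$ as
  the zero scheme of a regular sequence of length $c$ in a local scheme $A$ of
  an affine space over $F$. The fundamental class of $g$ lies in the motivic
  cohomology group $H^{2c,c}_Z(A)=\Z\cdot[Z_{\mathrm{red}}]$. It is the pullback
  of the class of the origin along the map $A\to\A^c$ given by the sequence.
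  This pullback is the intersection multiplicity, which equals $l$.

  Now G1 gives the functoriality in R1, as well as R2. The base change formula
  in R1 follows from G2 and \eqref{eq:length}. So does R3a, because the closed
  fiber of $\Spec(\OO_v)\to\Spec(\OO_{v'})$ has length $e$. Since $S$ is
  excellent, the normalization of a valuation ring in a finite extension is
  finite, and R3b follows from G3. In the situation of R3c the class $\res a$
  extends to $\Spec(\OO_v)$ by G1. This gives R3c, and with G3 also R3d. Rule
  R3e is part of G3. Pushforward from the normalization of
  $\overline{\{x\}}$ shows that the differential $d^1$ of \eqref{eq:niveau} has
  the components $\partial^x_y$. This proves (FD) and (C).

  If $\E$ is in the heart, \eqref{eq:niveau} has a single row by
  Theorem~\ref{thm:criterion}. The resulting isomorphism lifts a class in
  $H_p(X,\E)$ to a closed subset of dimension at most $p$ and restricts it to
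  the generic points. This description shows the compatibility with closed
  embeddings and basic maps. A short exact sequence in the heart gives a cofiber
  sequence of filtered spectra, which is short exact on the first pages. The
  last assertion is the usual comparison of connecting maps in this situation.
\end{proof}

\begin{corollary}\label{cor:natural}
  Let $\sP,\sN\in\DM(S)^\heartsuit$. Use G4 and Proposition~\ref{prop:cycle} to
  identify their homotopy presheaves on $\Sm_S$ with groups $A_\ast$.
  \begin{enumerate}
  \item A morphism $h_0\sP\to h_0\sN$ of cycle modules induces morphisms of
    presheaves $\pi_s\sP\to\pi_s\sN$ which commute with multiplication by units.
  \item For an exact sequence $0\to h_0\sN\to M\to h_0\sP\to0$ of cycle modules,
    the connecting homomorphisms are morphisms of presheaves
    $\pi_s\sP\to\pi_{s-1}\sN$ which anticommute with multiplication by units.
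  \end{enumerate}
\end{corollary}

\begin{proof}
  A morphism in $\Sm_S$ factors as a closed embedding followed by a smooth
  morphism. Let $i\colon Y\to X$ be a closed embedding with normal bundle
  $q\colon N\to Y$. In the deformation space, $N$ is the divisor of the
  deformation parameter $t$, with complement $X\times\Gm$. The deformation space
  is smooth over $S$ and maps to $X$, so G1 and G3 give
  \[ q^!\circ i^!=\partial\circ\{t\}\circ\pr_X^!. \]
  Since $q^!$ is invertible, all restriction maps are determined by basic maps.
  This proves (1). For (2), apply Lemma~\ref{lem:connecting}; the two signs
  coming from $\partial$ and $\{t\}$ cancel.
\end{proof}

\begin{lemma}\label{lem:local}
  Let $\E\in\DM(S)^\heartsuit$ and $M=h_0\E$. Let $X$ be smooth of relative
  dimension $r$, and let $y\in X$ lie over $t\in S$. Then
  $A_p(X^h_{(y)},M)=0$ for $p<\delta(t)+r$. If $M$ vanishes on the fields over
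  $t$, the same holds for $p=\delta(t)+r$.
\end{lemma}

\begin{proof}
  Throughout, $X$ may be replaced with a Nisnevich neighborhood of $y$. So
  assume that the given class is represented by a cycle on $X$, that $X_t$ is
  irreducible, and that there is an \'etale map $X\to\A^r_S$. Let $Z$ be the
  closure of the support of the cycle. The generic point of $X_t$ has dimension
  $\delta(t)+r$. Under either hypothesis it does not belong to $Z$. The class
  comes from some $a\in H_p(Z,\E)$. If $r=0$, then $y\notin Z$ and there is
  nothing to prove.

  Let $r>0$. The image of $Z_t$ in $\A^r_t$ lies in a hypersurface. After a
  substitution $x_i\mapsto x_i+x_r^{e_i}$ for $i<r$, its equation may be taken
  to be monic in $x_r$. Then $X\to W=\A^{r-1}_S$ is smooth of relative dimension
  one, and $Z\to W$ is quasi-finite at $y$. Over a Nisnevich neighborhood of the
  image of $y$ in $W$, the scheme $Z$ splits off a finite open and closed part
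  containing $y$. Removing the rest from $X$, one may assume that $Z\to W$ is
  finite.

  Put $Y=X\times_WZ$. The projection $\rho\colon Y\to X$ is finite. The
  projection $q\colon Y\to Z$ is smooth of relative dimension one, and its
  diagonal section $\sigma$ is an effective Cartier divisor. The preimage of
  $X_{(y)}$ in $Y$ is semilocal. Hence this divisor has an equation $f$ over
  some open neighborhood $X^0$ of $y$. Over $X^0$, G1 and G3 give
  \[ \sigma_\ast a=\sigma_\ast\sigma^!q^!a
     =\sigma_\ast\partial(\{f\}\cdot q^!a)=0. \]
  The given class is $\rho_\ast\sigma_\ast a$, so it vanishes on $X^0$.
\end{proof}

\begin{lemma}\label{lem:maps}
  Let $m,n\in\Z$ and $\sP,\sQ\in\DM(S)$. Assume the following for all smooth
  $X$.
  \begin{enumerate}
  \item $\pi_s\sQ(X)=0$ for $s>m$, and $h_\ast\sQ$ vanishes on the fields over
    points outside $S_{\geq n}$.
  \item $\pi_s\sP(X^h_{(y)})=0$ for $s<m$ and all $y\in X$ lying over
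    $S_{\geq n}$.
  \end{enumerate}
  Then $\pi_m$ is a bijection from $[\sP,\sQ]_{\SH(S)}$ to the set of weight
  preserving morphisms of presheaves $\pi_m\sP\to\pi_m\sQ$ on $\Sm_S$ which
  commute with multiplication by units.
\end{lemma}

\begin{proof}
  Let $P_w$ be the presheaf of spectra
  $X\mapsto\map(\Sigma^{0+(w)}X_+,\sP)$, and define $Q_w$ likewise. Let $R$ be
  the Nisnevich sheafification of the sectionwise truncation $\tau_{<m}P_w$. The
  first claim is that $\map(R,Q_w)=0$.

  Let $U$ run through the open subsets of $S$ containing $S_{\geq n}$. By (1)
  and \eqref{eq:niveau}, $Q_w(X)\to Q_w(X_U)$ is an equivalence. Hence
  $\map(R,Q_w)$ does not change if $R$ is replaced with $X\mapsto R(X_U)$, or
  with $R'\colon X\mapsto\colim_UR(X_U)$. The filtration by dimension of
  supports on $R'(X)$ is finite. Its graded pieces are sums of fibers of maps
  \[ R(X_{(y)})\to R(X_{(y)}\minus\{y\}), \]
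  where $y$ lies over $S_{\geq n}$. The subset $S_{\geq n}$ is stable under
  generization. By (2), all Nisnevich stalks of $R$ on these two schemes
  therefore vanish. Both schemes are Noetherian of finite dimension, so source
  and target are zero. Thus $R'=0$, which proves the claim.

  Consequently the space of maps $P_w\to Q_w$ agrees with the space of maps
  $\tau_{\geq m}P_w\to Q_w$. As $Q_w$ is sectionwise $m$-truncated, this is the
  discrete set $\mathrm{Hom}(\pi_mP_w,\pi_mQ_w)$. The space of maps
  $\sP\to\sQ$ is the limit of these sets along the equivalences
  $\Omega_{\Gm}P_{w-1}\simeq P_w$ and $\Omega_{\Gm}Q_{w-1}\simeq Q_w$. On
  homotopy presheaves the latter are given by $a\mapsto\{t\}\cdot\pr_X^\ast a$,
  where $t$ is the coordinate on $X\times\Gm$. Every unit is a pullback of $t$.
  Hence the limit consists of the families commuting with all units.
\end{proof}

\section{The heart}
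\label{sec:heart}

By Proposition~\ref{prop:cycle} and Corollary~\ref{cor:faithful}, $h_0$ is an
exact and faithful functor $\DM(S)^\heartsuit\to\Cyc(S)$. Residue fields of $S$
need not be perfect, so D\'eglise's theorem has to be extended first.

\begin{proposition}\label{prop:field}
  For every field $k$, the functor $h_0\colon\DM(k)^\heartsuit\to\Cyc(k)$ is an
  equivalence.
\end{proposition}

\begin{proof}
  A suspension reduces the statement to the case $\delta=0$. Let $\E,\E'$ be in
  the heart, and let $\phi\colon h_0\E\to h_0\E'$ be a morphism. By
  Proposition~\ref{prop:cycle} and Lemma~\ref{lem:local}, the pair $(\E,\E')$
  satisfies the hypotheses of Lemma~\ref{lem:maps} with $m=n=0$. Thus
  Corollary~\ref{cor:natural}(1) yields a map $\E\to\E'$ which agrees with
  $\phi$ on $A^0$. It is a map of motives by Proposition~\ref{prop:heart}, and
  it induces $\phi$ by the uniqueness in Lemma~\ref{lem:rigid}.

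  Now let $M$ be a cycle module. On the small Nisnevich site of a smooth scheme,
  the terms of $C_\ast(-,M)$ are sums of direct images from points, and hence
  acyclic sheaves. By Theorem~\ref{thm:rost}(2) they resolve $A^0(-,M)$. So the
  presheaf of Theorem~\ref{thm:rost}(4) is a Nisnevich sheaf whose cohomology is
  given by the groups $A_\ast(X,M)$. This cohomology is $\A^1$-invariant by
  Theorem~\ref{thm:rost}(3). Localization and R3d show that the cohomology of
  $X\times\Gm$ is the sum of two copies of that of $X$, embedded by $\pr_X^\ast$
  and $\{t\}\pr_X^\ast$. The graded pieces of $A^0(-,M)$ therefore form a
  motivic spectrum $\E$ with structure maps $\{t\}\pr_X^\ast$. It satisfies
  $\pi_0\E=A^0(-,M)$, and units act on both sides in the same way.

  The other homotopy sheaves of $\E$ vanish. By Lemma~\ref{lem:milnor} and
  Theorem~\ref{thm:criterion}, $\E$ lies in $\SH(k)^\heartsuit$. Over
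  $\Gm\times\Gm$, Morel's relation $[t_1t_2]=[t_1]+[t_2]+\eta[t_1][t_2]$ holds
  in the motivic sphere spectrum, while $\{t_1t_2\}=\{t_1\}+\{t_2\}$ on $M$.
  Multiplication by $\{t_1\}\{t_2\}$ is injective on classes pulled back from
  $X$. Hence $\eta$ acts trivially on $\pi_0\E$, and on $h_0\E$ by
  Lemma~\ref{lem:milnor}. So $\E$ is a motive by Proposition~\ref{prop:heart}.
  Finally, Lemma~\ref{lem:rigid} extends the isomorphism
  $A^0(-,h_0\E)\cong\pi_0\E=A^0(-,M)$ to an isomorphism $h_0\E\cong M$.
\end{proof}

Say that a cycle module \emph{lives on} a subset $T\subset S$ if it vanishes on
all fields over points outside $T$. The same phrase is used for an object $\E$
of the heart and refers to $h_0\E$. Put $S_n=\{t\in S:\delta(t)=n\}$.

\begin{lemma}\label{lem:strata}
  Let $n\in\Z$.
  \begin{enumerate}
  \item Every $\E\in\DM(S)^\heartsuit$ has a subobject $\sN$ with
    $h_0\sN=(h_0\E)_{\leq n}$.
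  \item The functor $h_0$ restricts to an equivalence between the objects living
    on $S_n$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For a closed embedding $\iota\colon Z\to S$, base change gives
  $H_\ast(X,\iota_\ast\iota^!\E)=H_\ast(X\times_SZ,\E)$. Hence
  $\iota_\ast\iota^!\E\to\E$ picks out the part of $h_\ast\E$ lying over $Z$.
  The filtered colimit over all $Z$ with $\delta(Z)\leq n$ proves (1), by
  Theorem~\ref{thm:criterion}.

  Let $x_t\colon\Spec(k(t))\to S$ be a point of $S_n$, and give $\Spec(k(t))$
  the dimension $n$. For $\G\in\DM(k(t))$, base change gives
  $H_\ast(X,x_{t\ast}\G)=H_\ast(X_t,\G)$, compatibly with the operations used in
  Proposition~\ref{prop:cycle}. So $x_{t\ast}$ preserves hearts and corresponds
  to extension by zero of cycle modules. Suppose that $\sN$ lives on $S_n$, and
  put $\sN_t=\iota_\ast\iota^!\sN$ for $Z=\overline{\{t\}}$. This object lives
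  on $\{t\}$. The maps $\bigoplus_t\sN_t\to\sN$ and
  $\sN_t\to x_{t\ast}x_t^\ast\sN_t$ induce isomorphisms on fiber homology, the
  second one by continuity. Hence they are equivalences. A cycle module living
  on $S_n$ is likewise the sum of its parts over the points $t\in S_n$, and
  morphisms respect this decomposition. Now Proposition~\ref{prop:field}
  implies (2).
\end{proof}

\begin{theorem}\label{thm:main}
  Let $S$ be an excellent Noetherian scheme of finite Krull dimension with a
  dimension function. Then
  \[ h_0\colon\DM(S)^\heartsuit\to\Cyc(S) \]
  is an equivalence of abelian categories.
\end{theorem}

\begin{proof}
  It will be shown by descending induction on $n$ that $h_0$ is full and
  essentially surjective on the objects living on $S_{\geq n}$. This is trivial
  for large $n$, and for small $n$ it is the theorem.

  Let $\sP$ and $\sN$ be objects of the heart living on $S_{\geq n+1}$ and on
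  $S_n$, respectively. For $X$ smooth of relative dimension $r$, the points over
  $S_n$ have dimension at most $n+r$. Hence
  $\pi_s(\Sigma\sN)(X)=A_{s-1+r}(X,h_0\sN)$ vanishes for $s>n+1$. If $y\in X$
  lies over $S_{\geq n}$, then $\pi_s\sP(X^h_{(y)})=0$ for $s\leq n$ by
  Lemma~\ref{lem:local}. Here the first part of that lemma is used over
  $S_{\geq n+1}$, and the second part over $S_n$. So Lemma~\ref{lem:maps}
  applies to $(\sP,\Sigma\sN)$ with $m=n+1$. The suspension isomorphism
  anticommutes with multiplication by units. Thus maps $\sP\to\Sigma\sN$ in
  $\SH(S)$ correspond bijectively to the weight preserving homomorphisms
  \begin{equation}\label{eq:attach}
    A_{n+1+r}(X,h_0\sP)\to A_{n+r}(X,h_0\sN)
  \end{equation}
  which are natural on $\Sm_S$ and anticommute with multiplication by units. By
  Proposition~\ref{prop:cycle}, the sign of this bijection can be chosen such
  that the map classifying an extension in $\DM(S)^\heartsuit$ corresponds to
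  the connecting homomorphism of its cycle modules.

  To prove fullness, let $\E,\E'$ live on $S_{\geq n}$, and let
  $\phi\colon h_0\E\to h_0\E'$ be a morphism. Lemma~\ref{lem:strata}(1) gives
  cofiber sequences $\sN\to\E\to\sP\to\Sigma\sN$ and
  $\sN'\to\E'\to\sP'\to\Sigma\sN'$, with $\sN,\sN'$ living on $S_n$ and
  $\sP,\sP'$ living on $S_{\geq n+1}$. The morphisms $\phi_{\leq n}$ and
  $\phi_{>n}$ come from maps $\sN\to\sN'$ and $\sP\to\sP'$, by
  Lemma~\ref{lem:strata}(2) and by induction. The two resulting composites
  $\sP\to\Sigma\sN'$ give the same homomorphism \eqref{eq:attach}, because
  $\phi$ commutes with connecting homomorphisms. Hence they agree, and the two
  maps extend to a map $\E\to\E'$. It is a map of motives by
  Proposition~\ref{prop:heart}. On any given field it induces $\phi_{\leq n}$ or
  $\phi_{>n}$, so it induces $\phi$.

  To prove essential surjectivity, let $M$ be a cycle module living on
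  $S_{\geq n}$. Choose $\sN$ and $\sP$ with $h_0\sN=M_{\leq n}$ and
  $h_0\sP=M_{>n}$. By Corollary~\ref{cor:natural}(2), the connecting
  homomorphism of $M$ is a family as in \eqref{eq:attach}. Let $\E$ be the fiber
  of the corresponding map $\sP\to\Sigma\sN$. It is an extension of $\sP$ by
  $\sN$ in $\SH(S)^\heartsuit$. On any given field, $h_0\E$ agrees with $h_0\sN$
  or with $h_0\sP$, so $\eta$ acts trivially on it. By
  Proposition~\ref{prop:heart} the extension lies in $\DM(S)^\heartsuit$.

  The cycle modules $M'=h_0\E$ and $M$ now have the same value on every field.
  They also have the same structure maps, except possibly for the residues
  $\partial_v$ from a field over $S_{\geq n+1}$ to a field over $S_n$. For $X$
  smooth of relative dimension $r$, consider the difference of the differentials
  \[ \epsilon=d_M-d_{M'}\colon C_{p+1}(X,M_{>n})\to C_p(X,M_{\leq n}). \]
  It commutes with \'etale pullback. It anticommutes with the differentials of
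  $M_{>n}$ and $M_{\leq n}$, because $d_M^2=0=d_{M'}^2$. On homology it induces
  the difference of the connecting homomorphisms of $M$ and $M'$, which is zero
  for $p=n+r$ by construction.

  The claim is that $\epsilon=0$. This is proved for fixed $r$ and all $X$ by
  descending induction on $p$. The target vanishes for $p>n+r$. Let $p\leq n+r$,
  and let $a\in M_{>n}(k(z))$ for a point $z$ with $\delta(z)=p+1$. Let $y$ be a
  point over $S_n$ with $\delta(y)=p$. The boundary of $a$ in
  $C_p(X,M_{>n})$ involves finitely many points of dimension $p$, all different
  from $y$. Remove their closures from $X$, so that $a$ becomes a cycle. If
  $p=n+r$, then $\epsilon(a)$ is zero in $A_{n+r}(X,M_{\leq n})$, which is a
  subgroup of $C_{n+r}(X,M_{\leq n})$. If $p<n+r$, Lemma~\ref{lem:local} applied
  to $\sP$ shows that $a=db$ on a Nisnevich neighborhood of $y$. There
  $\epsilon(a)=-d\epsilon(b)=0$ by induction. In both cases the component of
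  $\epsilon(a)$ at $y$ vanishes, which proves the claim.

  Every valuation ring is a local ring of a locally closed subscheme of some
  $\A^r_S$. Hence every $\partial_v$ is a component of the differential on such
  an affine space. Since $\epsilon=0$, the remaining residues of $M$ and $M'$
  agree as well, and $h_0\E\cong M$.
\end{proof}

\begin{corollary}\label{cor:represent}
  For every cycle module $M$ over $S$ there is a motive $\mathsf{H}M$, depending
  functorially on $M$, such that $A_p(X,M)\cong H_p(X,\mathsf{H}M)$ for all
  $S$-schemes $X$. In particular,
  \[ \mathrm{CH}_p(X)\cong[\Sigma^{2p,p}f_!\unit_X,\mathsf{H}\KMil]_{\SH(S)} \]
  holds with integral coefficients, for $f\colon X\to S$ with arbitrary
  singularities.
\end{corollary}

\begin{proof}
  Combine Theorem~\ref{thm:main}, Proposition~\ref{prop:cycle}, and
  Example~\ref{ex:milnor}.
\end{proof}

\begin{remark}\label{rem:deep}
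  If $\dim S\geq2$, a cycle module has residues which skip levels of the
  dimension filtration. For example, blowing up a closed point on a regular
  surface gives a valuation on its function field whose residue field lies over
  that point. The proof of Theorem~\ref{thm:main} needs no separate treatment of
  such valuations. The reason is that Lemma~\ref{lem:local} only asks the support
  of a cycle to avoid the generic point of a single fiber. It does not require
  flatness over $S$, and so the base never has to be modified.
\end{remark}

\end{document}
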